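\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[mathscr]{euscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\mb}[1]{{\mathbf #1}}
\newcommand{\mf}[1]{{\mathfrak #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\ms}[1]{{\mathscr #1}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}

\title[Metastable phases in infinite volume]{Metastable phases and
$\Gamma$-expansion of the large deviations rate functional of spin
systems in infinite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

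\begin{document}

\begin{abstract}
Consider a finite-range Metropolis dynamics on a discrete torus. Let
$\ms I$ be its Donsker--Varadhan rate functional per unit volume, in the
limit in which the volume diverges at fixed temperature. Under a
hypothesis on the energy landscape, we prove that at every sufficiently
low temperature the metastable states are genuine phases of $\ms I$.
Near the origin, the Legendre transform of $\ms I$ is the maximum of
finitely many $C^1$ functions, one for each state, and all these states
coexist under an exponentially small bias of the trajectories. We deduce
the slow terms of the $\Gamma$-expansion of $\ms I$, whose weights are
nucleation rates. The hypothesis holds for the two-dimensional Ising
model in any field $0<h<4$. This model has a unique Gibbs state, yet it
undergoes a first-order dynamical phase transition. For non-degenerate
$h<1$, the critical bias is asymptotic to one half of the
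Eyring--Kramers nucleation rate.
\end{abstract}

\keywords{Large deviations, metastability, $\Gamma$-convergence,
dynamical phase transition, Pirogov--Sinai theory}
\subjclass[2020]{60K35, 60F10, 82C22, 82C26}

\maketitle

\section{Introduction}
\label{sec1}

Let $S$ be a finite set and $\Omega=S^{\bb Z^d}$, $d\ge1$. We write
$|x|$ for the supremum norm on the lattice and $\tau_x$ for the
translation $(\tau_x\sigma)(y)=\sigma(x+y)$. The configuration obtained
from $\sigma$ by giving the value $i$ to the spin at $x$ is denoted by
$\sigma^{x,i}$. A function on $\Omega$ is \emph{local} if it depends on
finitely many spins. Fix a local function $\mf h$ and consider the
formal Hamiltonian $\bb H(\sigma)=\sum_x\mf h(\tau_x\sigma)$. Choose an
integer $r\ge1$ such that $\bb H(\sigma^{x,i})-\bb H(\sigma)$ depends
only on the spins within distance $r$ of $x$.

Denote by $(\sigma_t:t\ge0)$ the Metropolis dynamics at inverse
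temperature $\beta$ on the discrete torus $\bb T_N$ of side $N$. It
jumps from $\sigma$ to $\sigma'=\sigma^{x,i}$, $i\neq\sigma(x)$, at rate
\begin{equation}
\label{rates}
c(\sigma,\sigma')\,=\,e^{-\beta\,[\bb H(\sigma')-\bb H(\sigma)]_+}\;,
\end{equation}
and it is reversible for the Gibbs measure $\pi\propto e^{-\beta\bb H}$.

Let $\ms P$ be the set of translation invariant probability measures on
$\Omega$, with the weak topology. Extending the configurations
periodically, define the empirical field
\begin{equation*}
L^N_t\,:=\,\frac1{tN^d}\int_0^t\sum_{x\in\bb T_N}
\delta_{\tau_x\sigma_s}\,{\rm d}s\;\in\;\ms P\;.
\end{equation*}
By Donsker and Varadhan \cite{dv}, as $t\to\infty$, $L^N_t$ satisfies a
large deviations principle with speed $tN^d$ and a convex rate
functional $\ms I_N$. For local $V$, its Legendre transform is
\begin{equation*}
\Lambda_N(V)\,:=\,\sup_{\mu\in\ms P}\{\mu(V)-\ms I_N(\mu)\}
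\,=\,\lim_{t\to\infty}\frac1{tN^d}\log\mb E\big[e^{tN^dL^N_t(V)}\big]\;.
\end{equation*}

Recall that functionals $F_n$ \emph{$\Gamma$-converge} to $F$ if
$\liminf_nF_n(\mu_n)\ge F(\mu)$ whenever $\mu_n\to\mu$, and if each
$\mu$ is the limit of a sequence along which $F_n(\mu_n)\to F(\mu)$. The
following result is routine. It is proved in Section \ref{sec3}.

\begin{proposition}
\label{p1}
Fix $\beta$. The limit $\Lambda(V):=\lim_N\Lambda_N(V)$ exists for every
local $V$, and $\ms I_N$ $\Gamma$-converges to
\begin{equation*}
\ms I(\mu)\,:=\,\sup_{V\text{ local}}\{\mu(V)-\Lambda(V)\}\;.
\end{equation*}
Moreover, $\Lambda(V)=\max_{\mu\in\ms P}\{\mu(V)-\ms I(\mu)\}$.
\end{proposition}

Thus $\ms I$ governs the large deviations of $L^N_t$ as $t\to\infty$ and
then $N\to\infty$: $\ms I(\mu)$ is the cost, per unit time and unit
volume, of keeping the system in the state $\mu$. We refer to \cite{dp}
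for space-time large deviations at the process level. We write
$\ms I_\beta$ when $\beta$ varies.

\subsection*{Metastability in infinite volume}

On a fixed finite state space, the metastable behaviour of a sequence of
Markov chains is encoded in the $\Gamma$-expansion of its rate
functional. This was proved in \cite{bgl} for reversible chains, in
\cite{la} without reversibility, and by Kim and Landim \cite{kl} for the
measure-current functional; see \cite{dgm,lm,ks} for diffusions. For the
dynamics \eqref{rates}, the finite-state results concern the limit
$\beta\to\infty$ with $N$ fixed. Here the volume diverges first, and the
main theorem holds at fixed temperature.

In this regime it is not even clear what a metastable state is. The
standard example is the minus state of the Ising model in a positive
field. It is not a Gibbs state \cite{lr}, and the free energy cannot be
continued analytically to it \cite{is}. It is usually described by a
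restricted ensemble, from which large droplets are removed by hand
\cite{pl}, or as a transient regime of the dynamics \cite{ds,ss,cm}. The
low-temperature nucleation time has been computed in fixed volumes
\cite{ns,bm}, and in volumes which grow with $\beta$ more slowly than
the inverse of the nucleation rate \cite{bhs}.

Another answer was proposed in the physics literature \cite{ku,jg,ja}: a
long-lived state should become a phase in space-time when the
trajectories are biased in its favour. If the cost of staying in that
state is sub-extensive, a variational bound yields a first-order
transition at zero bias. This happens in mean-field models and in
kinetically constrained ones \cite{bt}; see also \cite{gj} for
mean-field and one-dimensional Ising models in a field. For a
short-range system away from coexistence the cost is extensive, and the
same bound only yields a steep crossover. We are not aware of a proof
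that this crossover is a true singularity.

The main result of the article provides one. Under a hypothesis on the
energy landscape, and for each large $\beta$, we show that for small $V$
\begin{equation}
\label{informal}
\Lambda(V)\,=\,\max_{q}\,\lambda_q(V)\;,\qquad
\lambda_q(V)\,\approx\,V(\mb q)-J_q\;.
\end{equation}
The maximum runs over the stable and metastable configurations $\mb q$,
each $\lambda_q$ is a $C^1$ function, and $J_q\ge0$ plays the role of
the nucleation rate out of $\mb q$. The first identity is exact. Hence a
metastable state is a vertex of a flat face of $\ms I$, just as a pure
phase is a vertex of a flat face of the equilibrium free energy. No
restriction on the droplets enters this description. Letting
$\beta\to\infty$ in \eqref{informal} gives the slow terms of the
$\Gamma$-expansion of $\ms I_\beta$.

The article is organised as follows. The results are stated in Section
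\ref{sec2}. Section \ref{sec3} deals with the thermodynamic limit. In
Section \ref{sec4} we represent trajectories by contours, and in Section
\ref{sec5}, which contains the main estimate, we bound their weights. We
prove the general results in Section \ref{sec6} and examine the Ising
model in Section \ref{sec7}.

\section{Notation and results}
\label{sec2}

\subsection*{The main assumption}

Fix a non-empty subset $Q$ of $S$. For $q\in Q$, denote by $\mb q$ the
configuration identically equal to $q$. These configurations are called
\emph{pure}. A \emph{path} is a finite sequence in $\Omega$ whose
consecutive terms differ at exactly one site. We assume that there are
constants $\Delta>0$ and $\Theta\ge0$ with the following properties.
\begin{itemize}
\item[(H1)] $\bb H(\mb q^{0,i})-\bb H(\mb q)\ge\Delta$ for all $q\in Q$
and $i\neq q$.
\item[(H2)] From every configuration $\sigma$ which is not pure there is
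a path which ends at an energy strictly below $\bb H(\sigma)$ and never
exceeds $\bb H(\sigma)+\Theta$.
\item[(H3)] $(1+d/2)\,\Theta<\Delta$.
\end{itemize}
In the terminology of \cite{mnos}, (H2) bounds the stability level of
the configurations which are not pure. A droplet may then survive for a
time $e^{\beta\Theta}$ and diffuse over a distance $e^{\beta\Theta/2}$.
Condition (H3) says that a pure configuration is unlikely to change in a
space-time box of these dimensions.

\subsection*{The phase diagram}

Fix $q\in Q$, a local function $V$, a cube $U$ and a time $t$. Start the
dynamics from $\mb q$ on a torus much larger than $U$. Condition on the
event that $\sigma_t=\mb q$ and that no spin outside $U$ changes during
$[0,t]$. Denote by $\mb P^{q,V}_{U,t}$ the probability measure obtained
by weighting this conditional law with
$\exp\{\int_0^t\sum_xV(\tau_x\sigma_s)\,{\rm d}s\}$. It is the law of
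the biased dynamics with space-time boundary condition $q$.

\begin{theorem}
\label{t1}
Assume {\rm(H1)--(H3)}. There exist $c_*>0$, $\kappa\in(0,\Delta)$ and
$\beta_0$ such that, for each $\beta\ge\beta_0$, the following holds for
some integer $\ell\ge e^{c_*\beta}$ and some $T>0$. Set
$\epsilon=e^{-c_*\beta}$. Let $\ms V$ be the space of functions of the
spins in $\{|x|\le\ell\}$, and
$\ms V_0=\{V\in\ms V:\|V\|_\infty<e^{-\beta\kappa}\}$. There are $C^1$
functions $\lambda_q\colon\ms V_0\to\bb R$, $q\in Q$, such that:
\begin{itemize}
\item[(a)] $\Lambda(V)=\max_{q\in Q}\lambda_q(V)$ for all $V\in\ms V_0$.
\item[(b)] The numbers $J_q:=-\lambda_q(0)$ belong to
$[0,|S|e^{-\beta\Delta}]$, and
\begin{equation*}
|D\lambda_q(V)\,W-W(\mb q)|\,\le\,\epsilon\,\|W\|_\infty\;,\quad
V\in\ms V_0\;,\;\;W\in\ms V\;.
\end{equation*}
\item[(c)] Suppose that $\lambda_q(V)=\Lambda(V)$. For every cube $U$
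whose side is a multiple of $\ell$ and every multiple $t$ of $T$,
\begin{equation*}
\mb P^{q,V}_{U,t}[\sigma_s(x)=q]\,\ge\,1-\epsilon\;,\quad
x\in U\;,\;\;0\le s\le t\;.
\end{equation*}
\end{itemize}
\end{theorem}

We say that $q$ is \emph{stable} at $V$ if $\lambda_q(V)=\Lambda(V)$. By
(c), the biased dynamics then remains in the phase $q$ however large the
volume and however long the time. Denote by $\ms M(V)$ the set of
maximisers of $\mu(V)-\ms I(\mu)$.

\begin{corollary}
\label{c1}
Let $\beta$ be large. For $V\in\ms V_0$, the restrictions to $\ms V$ of
the measures in $\ms M(V)$ form the simplex whose vertices are the
linear functionals $D\lambda_q(V)$, with $q$ stable at $V$. There is
$V^*\in\ms V_0$ at which every $q\in Q$ is stable. In particular, there
exist $\mu_q\in\ms P$, $q\in Q$, such that $\ms I$ is affine on their
convex hull and
\begin{equation*}
\mu_q\{\sigma(x)=q\text{ for all }|x|\le\ell\}\,\ge\,1-\epsilon\;,\qquad
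|\ms I(\mu_q)-J_q|\,\le\,4\,\epsilon\,\max_{p\in Q}J_p\;.
\end{equation*}
\end{corollary}

\subsection*{The $\Gamma$-expansion}

The next result identifies all the terms of the expansion of
$\ms I_\beta$ beyond the time-scale $e^{\beta\kappa}$. We adopt the
convention $0\cdot\infty=0$.

\begin{theorem}
\label{t2}
Assume {\rm(H1)--(H3)}. Consider a sequence $\beta\to\infty$ and numbers
$\theta_\beta$ such that $\theta_\beta e^{-\beta\kappa}\to\infty$ and
$\theta_\beta J_q\to j_q\in[0,\infty]$ for each $q\in Q$. Then
$\theta_\beta\ms I_\beta$ $\Gamma$-converges to
\begin{equation*}
\mb I(\mu)\,:=\,
\begin{cases}
\sum_{q\in Q}\omega_q\,j_q&\text{if }\mu=\sum_{q\in Q}\omega_q\,\delta_{\mb q}\;,\\
+\infty&\text{otherwise}\;.
\end{cases}
\end{equation*}
\end{theorem}

\subsection*{The Ising model}

Let $d=2$, $S=Q=\{-1,+1\}$, and
\begin{equation*}
\bb H(\sigma)\,=\,-\frac12\sum_{\langle x,y\rangle}\sigma(x)\sigma(y)
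\,-\,\frac h2\sum_x\sigma(x)\;,
\end{equation*}
where the first sum runs over nearest-neighbour bonds. The minus
configuration is a strict local minimum as long as $h<4$. Let
\begin{equation*}
\psi(s)\,:=\,\Lambda\big(-s\,\sigma(0)\big)\;,\qquad
\mf i(m)\,:=\,\inf\{\ms I(\mu):\mu(\sigma(0))=m\}
\end{equation*}
be the cumulant generating function and the rate function of the
space-time average of the spins.

\begin{theorem}
\label{t3}
Fix $0<h<4$. Conditions {\rm(H1)--(H3)} hold with $\Delta=4-h$ and
$\Theta=[2-h]_+$. For all large $\beta$, $J_+=0<J_-=:J$, and there are
$s_c=(J/2)\{1+O(\epsilon)\}$ and $m_\pm=\pm1+O(\epsilon)$ such that:
\begin{itemize}
\item[(a)] $\psi$ is $C^1$ on
$(-e^{-\beta\kappa},e^{-\beta\kappa})\setminus\{s_c\}$. At $s_c$ both
phases are stable, $\psi'(s_c-)=-m_+$ and $\psi'(s_c+)=-m_-$.
\item[(b)] $\mf i$ is affine on $[m_-,m_+]$, with slope $-s_c$. On this
interval,
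\begin{equation*}
\mf i(m)\,=\,J\,\{(1-m)/2+O(\epsilon)\}\;.
\end{equation*}
\item[(c)] Suppose that $h<1$ and $2/h\notin\bb N$. Let
\begin{equation*}
L=\lceil2/h\rceil\;,\quad\Gamma_*=4L-h\,[L(L-1)+1]\;,\quad
K=\tfrac43\,(2L-1)\;.
\end{equation*}
Then $e^{\beta\Gamma_*}J\to K$ as $\beta\to\infty$. Hence
$e^{\beta\Gamma_*}\ms I_\beta$ $\Gamma$-converges to the functional
equal to $K\omega$ at
$\omega\,\delta_{\mb{-1}}+(1-\omega)\,\delta_{\mb{+1}}$,
$0\le\omega\le1$, and to $+\infty$ elsewhere.
\end{itemize}
\end{theorem}

We end the section with some remarks.

\begin{remark}
The quantity $Ke^{-\beta\Gamma_*}$ is the nucleation rate per site
obtained in \cite{bm,bhs}. Theorem \ref{t3} shows that it is the
asymptotic value of an intrinsic quantity, $\mf i(m_-)$, which is
defined in infinite volume and at fixed temperature. The lifetime of the
minus phase on $\bb Z^2$ is much shorter than $e^{\beta\Gamma_*}$: its
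exponent is $(\Gamma_*+2-h)/3$, because droplets created far away invade
the origin \cite{ds}. In infinite volume, therefore, the weights of the
$\Gamma$-expansion are nucleation rates and not inverse lifetimes.
\end{remark}

\begin{remark}
By compactness, (H2) involves only finitely many paths (see Section
\ref{sec5}). Conditions (H1)--(H3) are thus preserved by small
finite-range perturbations of $\bb H$, ferromagnetic or not. Two weakly
coupled copies of the Ising model give an example with four phases.

The results have the following limitations. The dynamics is reversible,
and currents are not considered. The threshold $\beta_0$ depends on
$\bb H$, so the limit $h\to0$ at fixed temperature is not covered. For
the Ising model in $d\ge3$, the hypotheses hold if $2d-2<h<2d$, but they
fail in small fields, where flat interfaces have a large stability
level.
\end{remark}

\begin{remark}
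The symmetrised generator is a quantum Hamiltonian, but it is not a
small perturbation of its diagonal part. Along a flat Ising interface,
with $h<2$, the diagonal terms are of order $e^{-\beta(2-h)}$ and the
off-diagonal ones of order $e^{-\beta(2-h)/2}$. The quantum
Pirogov--Sinai theory of \cite{bku,dff} therefore does not apply. The
new ingredient is the Peierls estimate of Proposition \ref{p2}. Its
proof borrows the use of relative form bounds on space-time blocks from
Yarotsky \cite{ya}, who deals with a single phase, and the exponential
weights from Davies \cite{da}. Given this estimate, we follow
Zahradn\'\i k's version of Pirogov--Sinai theory \cite{za,bi,fv}.
\end{remark}

\section{The thermodynamic limit}
\label{sec3}

An \emph{edge at $x$} is an unordered pair $\{\sigma,\sigma'\}$ of
configurations which differ only at $x$. Let
\begin{equation*}
w(\sigma,\sigma')\,:=\,\sqrt{c(\sigma,\sigma')\,c(\sigma',\sigma)}\,\le\,1\;,
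\qquad c_x(\sigma)\,:=\,\sum_{i\neq\sigma(x)}c(\sigma,\sigma^{x,i})\;.
\end{equation*}
Denote by $A_x$ the symmetric matrix with diagonal entries $c_x(\sigma)$
and off-diagonal entries $-w(\sigma,\sigma')$ on the edges at $x$.
Scalar products and norms refer to the counting measure. With
$u=\varphi/\sqrt\pi$,
\begin{equation}
\label{form}
\begin{aligned}
\ms D_x(\varphi)\,:=\,\langle\varphi,A_x\varphi\rangle
\,&=\,\sum\big[\sqrt{c(\sigma,\sigma')}\,\varphi(\sigma)
-\sqrt{c(\sigma',\sigma)}\,\varphi(\sigma')\big]^2\\
&=\,\sum\min\{\pi(\sigma),\pi(\sigma')\}\,[u(\sigma)-u(\sigma')]^2\;,
\end{aligned}
\end{equation}
where the sums run over the edges at $x$. These formulas also make sense
on the set of configurations in $\Omega$ which differ from $\mb q$ at
finitely many sites, with
$\pi(\sigma)=\exp\{-\beta[\bb H(\sigma)-\bb H(\mb q)]\}$.

Write $V_x=V\circ\tau_x$. By reversibility, the Donsker--Varadhan
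functional of a probability measure $\nu$ on $S^{\bb T_N}$ is
$I_N(\nu)=\sum_x\ms D_x(\sqrt\nu)$. If $\bar\nu\in\ms P$ denotes the
average of the translates of $\nu$, then
$\ms I_N(\mu)=\inf\{N^{-d}I_N(\nu):\bar\nu=\mu\}$. Moreover,
$N^d\Lambda_N(V)$ is the largest eigenvalue of
$\sum_{x\in\bb T_N}(V_x-A_x)$.

\begin{lemma}
\label{l1}
Let $F_n\colon\ms P\to[0,\infty]$ be convex. Suppose that
$F_n^*(V):=\sup_\mu\{\mu(V)-F_n(\mu)\}$ converges to a finite limit
$G(V)$ for every local $V$. Then $F_n$ $\Gamma$-converges to the unique
convex, lower semicontinuous functional $F$ such that $F^*=G$, namely
$F(\mu)=\sup_V\{\mu(V)-G(V)\}$.
\end{lemma}

\begin{proof}
The space $\ms P$ is compact and metrisable. Hence every subsequence has
a $\Gamma$-convergent subsequence, whose limit $F$ is convex and lower
semicontinuous, and $F_n^*(V)\to F^*(V)$ along it \cite{dm}. Thus
$F^*=G$. Since local functions are dense in $C(\Omega)$, the
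Fenchel--Moreau theorem identifies $F$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p1}]
The operator $\sum_x(V_x-A_x)$ is a sum of translates of a fixed matrix
which acts on finitely many spins. Place $\lfloor N/k\rfloor^d$ disjoint
cubes of side $k$ in $\bb T_N$, and erase the terms which are not
supported in one of them. This changes the operator by
$O(N^d/k+kN^{d-1})$ in norm. What remains is a sum of copies of one
matrix, acting on disjoint sets of spins. Hence $\limsup_N\Lambda_N(V)$
and $\liminf_N\Lambda_N(V)$ differ by $O(1/k)$, for every $k$. The other
assertions follow from Lemma \ref{l1}.
\end{proof}

The same argument shows that the boundary condition is irrelevant. For a
cube $U$, restrict $\sum_x(V_x-A_x)$, summed over $U$ or over a
neighbourhood of $U$ of fixed width, to the configurations equal to $q$
outside $U$. Then
\begin{equation}
\label{box}
\text{the largest eigenvalue of this matrix is}\quad
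|U|\,\Lambda(V)+o(|U|)\;.
\end{equation}

\section{Space-time contours}
\label{sec4}

\subsection*{The scales}

By (H3) we may fix $\alpha>0$ with
$(1+d/2)\Theta+2(d+2)\alpha<\Delta$. Let
$\kappa:=(1+d/2)\Theta+(2d+3)\alpha$, and
\begin{equation*}
b\,:=\,e^{\alpha\beta}\;,\quad
\ell\,:=\,\lceil e^{\beta(\Theta/2+2\alpha)}\rceil\;,\quad
T\,:=\,e^{\beta(\Theta+2\alpha)}\;,\quad v\,:=\,\ell^dT\;.
\end{equation*}
As $\beta\to\infty$,
\begin{equation}
\label{scales}
\Big(\frac bT+\frac{b^2}{\ell^2}\Big)e^{\beta\Theta}\to0\;,\qquad
v\,b^2e^{-\beta\Delta}\to0\;,\qquad v\,e^{-\beta\kappa}\to0\;.
\end{equation}
From now on $\beta$ is large and $V\in\ms V_0$. The letter $C$ denotes
constants which depend neither on $\beta$ nor on $V$.

Consider the blocks $B_z=\ell z+\{0,\dots,\ell-1\}^d$, $z\in\bb Z^d$,
and let $B^k_z=\bigcup_{|z'-z|\le k}B_{z'}$. A \emph{cell} is a point
$\xi=(z,n)\in\bb Z^{d+1}$; it represents $B_z\times[nT,(n+1)T)$. Two
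cells are \emph{adjacent} if they are at distance one in the supremum
norm, and connectedness refers to this relation. For a set of cells
$\mc W$, $\partial\mc W$ is the set of cells of $\mc W$ adjacent to its
complement.

\subsection*{Contours}

A \emph{trajectory of type $q$} is a right-continuous map
$s\mapsto\sigma_s$ from $\bb R$ to $\Omega$ which starts and ends at
$\mb q$ and has finitely many jumps. Each jump changes one spin, and
none occurs at a multiple of $T$. Denote by ${\rm d}\sigma$ the counting
measure on the sequence of visited configurations times the Lebesgue
measure on the ordered jump times. The weight of the cell $\xi=(z,n)$ is
\begin{equation*}
\Phi_\xi(\sigma)\,:=\,\exp\Big\{\int_{nT}^{(n+1)T}\sum_{x\in B_z}
(V_x-c_x)(\sigma_s)\,{\rm d}s\Big\}
\prod_{\text{jumps in }\xi}w(\sigma_{s-},\sigma_s)\;.
\end{equation*}
It depends only on the spins in $B^1_z$ during $[nT,(n+1)T)$.

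For $p\in Q$, the cell $\xi$ is \emph{$p$-correct} if all these spins
are equal to $p$ during the whole interval. In this case
$\Phi_\xi=e^{-e_p}$, where
\begin{equation*}
e_p\,:=\,v\,[c_0(\mb p)-V(\mb p)]\;.
\end{equation*}
By (H1) and \eqref{scales}, $|e_p|\le1$. A cell which is $p$-correct for
no $p\in Q$ is \emph{incorrect}. Adjacent correct cells have the same
label $p$.

Let $Y$ be a connected component of the finite set of incorrect cells.
In each component of $Y^c$, the cells adjacent to $Y$ form a connected
set \cite[Appendix B]{fv}. They are correct, so they have a common
label, which we assign to that component of $Y^c$. The set $Y$, together
with these labels, is a \emph{contour} $\gamma$ with \emph{support} $Y$.
Its \emph{type} is the label of the infinite component. We write
$|\gamma|=|Y|$, $\Int_p\gamma$ for the union of the finite components
labelled $p$, and $\Int\gamma=\bigcup_p\Int_p\gamma$. These sets have
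connected complements. Let $\diam\gamma$ be the longest side of the
smallest box which contains $Y$. Then
\begin{equation}
\label{geom}
\diam\gamma\le|\gamma|\;,\quad
|\Int\gamma|\le|\gamma|\diam\gamma\;,\quad
\sum_p|\partial\Int_p\gamma|\le3^{d+1}|\gamma|\;.
\end{equation}
There are at most $C^j$ contours with $|\gamma|=j$ whose support or
interior contains a given cell. Define
\begin{equation*}
\rho(\gamma)\,:=\,\int\prod_{\xi\in Y}\Phi_\xi(\sigma)\,{\rm d}\sigma\;,
\end{equation*}
where the integral runs over the trajectories whose only contour is
$\gamma$. Contours with $\rho(\gamma)=0$ are discarded; this does not
depend on $V$.

\subsection*{Partition functions}

Let $\mc W$ be a finite set of cells with connected complement, and let
\begin{equation*}
Z_q(\mc W)\,:=\,\int\prod_{\xi\in\mc W}\Phi_\xi(\sigma)\,{\rm d}\sigma\;,
\end{equation*}
where the integral runs over the trajectories for which all cells
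outside $\mc W\setminus\partial\mc W$ are $q$-correct.

Fix a trajectory and one of its contours $\gamma$. Keep the trajectory
on the support of $\gamma$, and replace it in every other cell by the
label of the component which contains that cell. Nothing changes on the
support or on the adjacent cells. We obtain a trajectory whose only
contour is $\gamma$ and which has the same weights on the support.
Conversely, such trajectories can be glued together if their supports
are disjoint and not adjacent and their labels match. The measure
${\rm d}\sigma$ factorises under this operation. Singling out the
\emph{external} contours, those which are in the interior of no other,
we get
\begin{equation}
\label{ext}
Z_q(\mc W)\,=\,\sum_{\{\gamma_i\}}e^{-e_q|\mc E|}
\prod_i\rho(\gamma_i)\prod_{p\in Q}Z_p(\Int_p\gamma_i)\;.
\end{equation}
The sum runs over families of mutually external contours of type $q$
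whose supports lie in $\mc W\setminus\partial\mc W$ and are at distance
at least two from each other. The set $\mc E$ is what remains of $\mc W$
after removing their supports and interiors.

For a function $\eta$ on the contours of type $q$ and any finite set of
cells $\mc W$, let $\Xi(\mc W;\eta):=\sum\prod_i\eta(\gamma_i)$. Here
the sum runs over the same families, except that the contours need not
be mutually external. Iterating \eqref{ext} yields
\begin{equation}
\label{poly}
Z_q(\mc W)=e^{-e_q|\mc W|}\,\Xi(\mc W;\zeta_q)\;,\quad
\zeta_q(\gamma):=\rho(\gamma)\,e^{e_q|\gamma|}
\prod_{p\in Q}\frac{Z_p(\Int_p\gamma)}{Z_q(\Int_p\gamma)}\;.
\end{equation}

\section{The Peierls estimate}
\label{sec5}

This section is devoted to the following bound.

\begin{proposition}
\label{p2}
Let $\mf t:=14^{-d}\alpha\beta$. For large $\beta$,
$\rho(\gamma)\le e^{-\mf t|\gamma|}$ for every contour $\gamma$ and
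every $V\in\ms V_0$.
\end{proposition}

Fix a contour $\gamma$ of type $q$, with support $Y$. For $n\in\bb Z$,
let
\begin{equation*}
Y_n\,:=\,\{z:(z,n)\in Y\}\;,\qquad U\,:=\,\bigcup_{z\in Y_n}B_z\;.
\end{equation*}
A site $x$ is a \emph{defect} of $\sigma$ if $\sigma$ does not coincide
with a pure configuration on $\{y:|y-x|\le r\}$. Denote by
$\mf n(\sigma)$ the number of defects. Let $X$ be the set of
configurations which have no defect outside $U$ and which, on each block
$B_z$ with $z\notin Y_n$, are equal to the label of $(z,n)$. The
trajectories which contribute to $\rho(\gamma)$ remain in $X$ during
$[nT,(n+1)T)$.

For $\sigma,\sigma'\in X$, let $\mathsf P_n(\sigma,\sigma')$ be the
integral of $\prod_{z\in Y_n}\Phi_{(z,n)}$ over the pieces of
trajectories which go from $\sigma$ to $\sigma'$ in this time interval,
remain in $X$, and make all cells $(z,n)$, $z\in Y_n$, incorrect. Extend
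$\mathsf P_n$ by zero to all finite perturbations of $\mb q$. Then
$\rho(\gamma)$ is at most the $(\mb q,\mb q)$ entry of the product of
these kernels over the times $n$ with $Y_n\neq\varnothing$. It is
therefore enough to prove that the operator norms satisfy
\begin{equation}
\label{slab}
\|\mathsf P_n\|\,\le\,e^{-\mf t\,|Y_n|}\;.
\end{equation}
We fix $n$ and shift time so that the interval is $[0,T)$. Functions on
$X$ are extended by zero, and
$\ms D(\varphi):=\sum_{x\in U}\ms D_x(\varphi)$.

An edge at $y$, or a jump along it, is \emph{isolated} if $y$ is not a
defect of one of its two endpoints. If $\sigma$ is that endpoint and
$\sigma'$ the other, then by (H1)
\begin{equation}
\label{iso}
\bb H(\sigma')-\bb H(\sigma)\ge\Delta\;,\quad
c(\sigma,\sigma')=w(\sigma,\sigma')^2\le e^{-\beta\Delta}\;,\quad
c(\sigma',\sigma)=1\;.
\end{equation}

\subsection*{The cost of a defect}

\begin{lemma}
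\label{l2}
For every function $\varphi$ on $X$,
\begin{equation*}
\langle\varphi,\mf n\varphi\rangle\,\le\,C\,e^{\beta\Theta}
\big\{\ms D(\varphi)+e^{-\beta\Delta}|U|\,\|\varphi\|^2\big\}\;.
\end{equation*}
\end{lemma}

\begin{proof}
The configurations with a defect at the origin form a compact subset of
$\Omega$, and none of them is pure. The sequence of spin changes which
(H2) provides for one of them also works in a neighbourhood of it. Hence
finitely many sequences suffice. It follows that there are $r_0$ and
$\delta_0>0$ such that, if $x$ is a defect of $\sigma$, there is a path
from $\sigma$ to a configuration $\sigma'$ with the following
properties. It has at most $C$ steps, all within distance $r_0$ of $x$;
it never exceeds $\bb H(\sigma)+\Theta$; and
$\bb H(\sigma')\le\bb H(\sigma)-\delta_0$.

Let $u=\varphi/\sqrt\pi$. By the Schwarz inequality,
\begin{equation}
\label{path}
\varphi(\sigma)^2\le2\,e^{-\beta[\bb H(\sigma)-\bb H(\sigma')]}\varphi(\sigma')^2
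+Ce^{\beta\Theta}\sum\min\{\pi(\varsigma),\pi(\varsigma')\}
[u(\varsigma)-u(\varsigma')]^2\;,
\end{equation}
where the sum runs over the edges $\{\varsigma,\varsigma'\}$ of the
path. We add \eqref{path} over $\sigma\in X$ and over the defects $x$ of
$\sigma$, which all lie in $U$. Each edge is used at most $C$ times. For
a given $x$, each endpoint $\sigma'$ is reached at most $C$ times.

By \eqref{form}, the last terms add up to at most
$Ce^{\beta\Theta}\sum_y\ms D_y(\varphi)$, where $y$ runs over the sites
within distance $r_0$ of $U$. A site $y\notin U$ is not a defect of any
element of $X$, and a jump at $y$ leaves $X$. Thus
$\ms D_y(\varphi)\le|S|e^{-\beta\Delta}\|\varphi\|^2$ for such $y$.

For the first terms we distinguish two cases. The pairs $(\sigma,x)$ for
which $\sigma'$ has a defect within distance $r_0$ of $x$ contribute at
most $Ce^{-\beta\delta_0}\langle\varphi,\mf n\varphi\rangle$. For large
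$\beta$ this is absorbed in the left-hand side. For the other pairs, the
site of the last step is not a defect of $\sigma'$. By \eqref{iso}, the
penultimate configuration has energy at least $\bb H(\sigma')+\Delta$,
so that $\bb H(\sigma)-\bb H(\sigma')\ge\Delta-\Theta$. These pairs
contribute at most $Ce^{\beta(\Theta-\Delta)}|U|\,\|\varphi\|^2$.
\end{proof}

\subsection*{Exponential weights}

Lemma \ref{l2} penalises the defects which persist. A cell may also be
incorrect because a defect is created or destroyed nearby, or because
one travels quickly through it. We handle the three possibilities with a
single exponential Chebyshev inequality.

\begin{proof}[Proof of Proposition \ref{p2}]
Let $F$ be a maximal subset of $Y_n$ whose points are at distance at
least $7$ from each other. The sets $B^3_z$, $z\in F$, are disjoint, and
$|F|\ge13^{-d}|Y_n|$. For $z\in F$, let
\begin{equation*}
g_z(\sigma)\,:=\,b\,\Big[\,1-\frac1\ell\,
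\dist\big(B^1_z,\{\text{defects of }\sigma\}\big)\Big]_+\;.
\end{equation*}
This function vanishes unless there is a defect in $B^2_z$, and it is
not affected by jumps outside $B^3_z$. A jump at $y$ modifies the set of
defects only within distance $r$ of $y$. If the jump is not isolated,
$y$ is a defect before and after it. Hence
\begin{equation}
\label{lip}
|g_z(\sigma')-g_z(\sigma)|\,\le\,rb/\ell\,\le\,1
\quad\text{on edges which are not isolated}\;.
\end{equation}

\smallskip\noindent{\sl Step 1: classification of the trajectories.}
Divide $[0,T)$ into $M=\lceil v\rceil$ equal intervals, of length at
most $\ell^{-d}$. Fix a trajectory which contributes to $\mathsf P_n$.
Let $F_1$ be the set of $z\in F$ for which an isolated jump occurs in
$B^3_z$, and $F_2=F\setminus F_1$.

Let $z\in F_2$. If $B^1_z$ never contained a defect, the configuration
would be pure on $B^1_z$ at all times. A single jump cannot change its
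label, so the cell would be correct. Therefore $g_z(\sigma_s)=b$ at some
time $s$. Let $E_z$ be the first of the $M$ intervals which contains
such a time, $t_z$ its left endpoint, and $N_z$ the number of jumps in
$B^3_z$ during $E_z$. By \eqref{lip}, $b\le g_z(\sigma_{t_z})+N_z$. Set
$\vartheta_z(s)=s/T-\mb 1\{s>t_z\}$, so that $|\vartheta_z|\le1$. An
integration by parts expresses $g_z(\sigma_{t_z})$ and gives
\begin{equation}
\label{saw}
b\,\le\,\frac1T\int_0^Tg_z(\sigma_s)\,{\rm d}s
\,+\sum_{\text{jumps}}\vartheta_z(s)\,[g_z(\sigma_s)-g_z(\sigma_{s-})]
\,+\,N_z\;.
\end{equation}

\smallskip\noindent{\sl Step 2: the tilted evolution.}
Fix $F_1$, $F_2$ and the intervals $E_z$, $z\in F_2$. Let
$g=T^{-1}\sum_{z\in F_2}g_z$. To a jump from $\sigma$ to $\sigma'$ at
time $s$, attach the factor $m_s(\sigma,\sigma')$ equal to
\begin{itemize}
\item $b$, if the jump is isolated and occurs in $B^3_z$ for some
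$z\in F_1$;
\item $\exp\{\vartheta_z(s)[g_z(\sigma')-g_z(\sigma)]+\mb 1\{s\in E_z\}\}$,
if it is not isolated and occurs in $B^3_z$ for some $z\in F_2$;
\item $1$, otherwise.
\end{itemize}
By \eqref{saw}, every trajectory with the given data satisfies
\begin{equation*}
e^{\int_0^Tg(\sigma_s)\,{\rm d}s}\prod_{\text{jumps}}m_s(\sigma_{s-},\sigma_s)
\;\ge\;b^{|F_1|}\,e^{b\,|F_2|}\;.
\end{equation*}
By the Feynman--Kac formula, the contribution of these trajectories to
$\mathsf P_n$ is bounded, entry by entry, by $b^{-|F_1|}e^{-b|F_2|}$
times the propagator over $[0,T]$ of the time-dependent matrix
\begin{equation*}
G_s\,:=\,\sum_{x\in U}(V_x-A_x)\,+\,g\,+\,R_s\quad\text{restricted to }X\;.
\end{equation*}
Here $R_s(\sigma,\sigma')=w(\sigma,\sigma')[m_s(\sigma,\sigma')-1]$ on
the edges, and $R_s$ vanishes elsewhere. By Gronwall's inequality, the
norm of this propagator is at most
\begin{equation}
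\label{gron}
\exp\int_0^T\sup_{\|\varphi\|=1}\langle\varphi,G_s\varphi\rangle\,{\rm d}s\;.
\end{equation}

\smallskip\noindent{\sl Step 3: the quadratic form.}
Let $\|\varphi\|=1$. The functions $V_x$ contribute at most
$e^{-\beta\kappa}|U|$. Since the sets $B^2_z$, $z\in F$, are disjoint,
$g\le(b/T)\,\mf n$.

Consider an isolated edge $\{\sigma,\sigma'\}$, ordered as in
\eqref{iso}, on which $m_s=b$. Its contribution to $\ms D(\varphi)$ is
$\delta^2$, where $\delta=w\varphi(\sigma)-\varphi(\sigma')$. Its
contribution to $\langle\varphi,R_s\varphi\rangle$ is at most
\begin{equation*}
2bw\,|\varphi(\sigma)|\,\big\{w|\varphi(\sigma)|+|\delta|\big\}
\,\le\,6b^2e^{-\beta\Delta}\varphi(\sigma)^2+\delta^2/4\;.
\end{equation*}
In total these edges give at most
$\ms D(\varphi)/4+Cb^2e^{-\beta\Delta}|U|$.

Consider now an edge at a site $y\in B^3_z$, $z\in F_2$, which is not
isolated. If $s\notin E_z$, the two orientations of the edge have
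reciprocal factors. By \eqref{lip}, the edge contributes
\begin{equation*}
2w\,\big\{\cosh\big(\vartheta_z(s)[g_z(\sigma')-g_z(\sigma)]\big)-1\big\}
\,\varphi(\sigma)\varphi(\sigma')
\,\le\,C\,\frac{b^2}{\ell^2}\,\{\varphi(\sigma)^2+\varphi(\sigma')^2\}\;.
\end{equation*}
Since $y$ is a defect of both endpoints, the sum of all these terms is
at most $C(b/\ell)^2\langle\varphi,\mf n\varphi\rangle$. If $s\in E_z$,
we only use that the factors are bounded by $e^2$. The edges in $B^3_z$
then contribute at most $C\ell^d$.

Collecting these bounds,
\begin{equation*}
\begin{aligned}
\langle\varphi,G_s\varphi\rangle\,\le\,&-\frac34\,\ms D(\varphi)
+C\Big(\frac bT+\frac{b^2}{\ell^2}\Big)\langle\varphi,\mf n\varphi\rangle\\
&+\,(Cb^2e^{-\beta\Delta}+e^{-\beta\kappa})\,|U|
+C\ell^d\sum_{z\in F_2}\mb 1\{s\in E_z\}\;.
\end{aligned}
\end{equation*}
By Lemma \ref{l2} and \eqref{scales}, the first line is at most
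$e^{-\beta\Delta}|U|$ for large $\beta$. Recall that $T|U|=v|Y_n|$ and
that $E_z$ has length at most $\ell^{-d}$. By \eqref{scales},
\eqref{gron} is at most $e^{C|Y_n|}$.

\smallskip\noindent{\sl Step 4: conclusion.}
The norm of a non-negative matrix increases with its entries. Summing
over $F_1$, $F_2$ and the intervals $E_z$, we obtain
\begin{equation*}
\|\mathsf P_n\|\,\le\,e^{C|Y_n|}\,\big(b^{-1}+Me^{-b}\big)^{|F|}
\,\le\,e^{C|Y_n|}\,(2/b)^{13^{-d}|Y_n|}\;,
\end{equation*}
because $M\le e^{C\beta}$ and $b=e^{\alpha\beta}$. This implies
\eqref{slab} for large $\beta$.
\end{proof}

\section{The phase diagram}
\label{sec6}

We use the following form of the cluster expansion; see \cite{kp} and
\cite[Chapter 5 and Section 7.4.1]{fv}. Suppose that $\mf t$ is larger
than a constant which depends only on $d$ and $|Q|$. Let $\eta$ be a
translation invariant function on the contours of type $q$ such that
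$0\le\eta(\gamma)\le e^{-\mf t|\gamma|/2}$. There is then a number
$\mf p(\eta)$ such that, for all finite $\mc W$,
\begin{equation}
\label{ce}
\big|\log\Xi(\mc W;\eta)-\mf p(\eta)\,|\mc W|\,\big|\le\tfrac12\,|\partial\mc W|\;,
\qquad0\le\mf p(\eta)\le\sum_{\gamma\ni0}\eta(\gamma)\le1\;.
\end{equation}
The last sum runs over the contours whose support contains the origin.
If, in addition, $\eta$ is a $C^1$ function of a finite-dimensional
parameter and $\|D\eta(\gamma)\|\le C_1|\gamma|^2e^{-\mf t|\gamma|/2}$,
then $\mf p$ is $C^1$ and
\begin{equation}
\label{ce2}
\|D\mf p\|\,\le\,C_1\,e^{-\mf t/4}\;.
\end{equation}

\subsection*{Metastable free energies}

Fix a smooth function $\phi\colon\bb R\to(-\infty,0]$ such that
$0\le\phi'\le1$ and $\phi(y)=y$ for $y\le-1$. Truncate the weights
\eqref{poly} by setting
\begin{equation*}
\log\hat\zeta_q(\gamma)\,:=\,-\,\mf t|\gamma|/2
+\phi\big(\log\zeta_q(\gamma)+\mf t|\gamma|/2\big)\;.
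\end{equation*}
Thus $\hat\zeta_q(\gamma)\le\min\{\zeta_q(\gamma),e^{-\mf t|\gamma|/2}\}$,
and $\hat\zeta_q(\gamma)=\zeta_q(\gamma)$ if
$\zeta_q(\gamma)\le e^{-\mf t|\gamma|/2-1}$. Let
\begin{equation*}
f_q:=e_q-\mf p(\hat\zeta_q)\;,\quad f:=\min_{q\in Q}f_q\;,\quad
a_q:=f_q-f\;,\quad\lambda_q:=-f_q/v\;.
\end{equation*}
Note that $|f|\le2$. A contour of type $q$ is \emph{small} if
$a_q\diam\gamma\le1$, and \emph{large} otherwise. The next lemma and its
proof follow \cite{za,bi}.

\begin{lemma}
\label{l3}
For large $\beta$, every small contour of type $q$ satisfies
$\zeta_q(\gamma)=\hat\zeta_q(\gamma)$. Moreover, for all $q\in Q$ and
all finite $\mc W$ with connected complement,
\begin{equation}
\label{zb}
e^{-f_q|\mc W|-|\partial\mc W|}\,\le\,Z_q(\mc W)\,\le\,
e^{-f|\mc W|+|\partial\mc W|}\;.
\end{equation}
\end{lemma}

\begin{proof}
The lower bound follows from \eqref{poly}, \eqref{ce} and
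$\zeta_q\ge\hat\zeta_q$. We prove the upper bound by induction on
$|\mc W|$, for all labels at once. Assume it for the sets with fewer
cells than $\mc W$. It then applies to the interiors of the contours in
$\mc W$. If such a contour, of type $q$, is small, Proposition \ref{p2}
and \eqref{geom} give
\begin{equation*}
\zeta_q(\gamma)\,\le\,e^{-\mf t|\gamma|+C|\gamma|+a_q|\Int\gamma|}
\,\le\,e^{-(\mf t-C-1)|\gamma|}\,\le\,e^{-\mf t|\gamma|/2-1}\;.
\end{equation*}
Hence it is not truncated. This also proves the first assertion once the
induction is complete.

In \eqref{ext}, fix the large external contours $\gamma_i$, and let
$\mc E$ now be what remains of $\mc W$ after removing their supports and
interiors. Apply \eqref{poly} in the interiors of the small external
contours. All contours which appear in this way are small, since their
diameters are smaller. The weights being non-negative, the sum over the
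small contours is at most
\begin{equation*}
e^{-e_q|\mc E|}\,\Xi(\mc E;\hat\zeta_q)\,\le\,
e^{-f_q|\mc E|+|\partial\mc E|/2}\;.
\end{equation*}
We have $|\partial\mc E|\le|\partial\mc W|+3^{d+1}\sum_i|\gamma_i|$. The
induction hypothesis and Proposition \ref{p2} yield
\begin{equation}
\label{large}
Z_q(\mc W)\,\le\,e^{-f|\mc W|+|\partial\mc W|/2}\sum_{\{\gamma_i\}}
e^{-a_q|\mc E|}\prod_ie^{-(\mf t-C)|\gamma_i|}\;.
\end{equation}

If $a_q=0$, there are no large contours and the proof is complete.
Otherwise, let
$\eta(\gamma)=e^{-\mf t|\gamma|/2}\,\mb 1\{\gamma\text{ is large}\}$ and
$\mf p=\mf p(\eta)$. A large contour has more than $1/a_q$ cells, so
\eqref{ce} gives $\mf p\le\sum_{j>1/a_q}3^{-j}\le a_q$. By \eqref{ce}
again,
\begin{equation*}
e^{-a_q|\mc E|}\,\le\,e^{-\mf p|\mc W|}\prod_i
e^{\mf p|\gamma_i|+\mf p|\Int\gamma_i|}
\,\le\,e^{-\mf p|\mc W|}\prod_ie^{C|\gamma_i|}\,\Xi(\Int\gamma_i;\eta)\;.
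\end{equation*}
For large $\mf t$, the sum in \eqref{large} is therefore at most
\begin{equation*}
e^{-\mf p|\mc W|}\sum_{\{\gamma_i\}}\prod_i\eta(\gamma_i)\,
\Xi(\Int\gamma_i;\eta)\,=\,e^{-\mf p|\mc W|}\,\Xi(\mc W;\eta)
\,\le\,e^{|\partial\mc W|/2}\;.\qedhere
\end{equation*}
\end{proof}

\subsection*{Proofs of the general results}

\begin{proof}[Proof of Theorem \ref{t1}]
Take $c_*=14^{-d}\alpha/5$. Consider
\begin{equation*}
U=\{0,\dots,k\ell-1\}^d\;,\quad t=nT\;,\quad
\mc W=\{-2,\dots,k+1\}^d\times\{-1,\dots,n\}\;.
\end{equation*}
The trajectories which contribute to $Z_q(\mc W)$ are exactly those
which are equal to $q$ outside $U\times[0,t]$.

(a) Choose $q$ with $a_q=0$. By the Feynman--Kac formula, up to a factor
independent of $n$, $Z_q(\mc W)$ is the $(\mb q,\mb q)$ entry of
$e^{tG}$, where $G$ is a matrix of the form considered in \eqref{box}.
As $G$ is irreducible, $t^{-1}\log Z_q(\mc W)$ converges, as
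$n\to\infty$, to its largest eigenvalue, which is
$(k\ell)^d\Lambda(V)+o(k^d)$. On the other hand, by \eqref{zb},
\begin{equation*}
\log Z_q(\mc W)\,=\,-f\,n\,k^d+O(nk^{d-1}+k^d)\;.
\end{equation*}
Letting $n\to\infty$ and then $k\to\infty$ gives
$\Lambda(V)=-f/v=\max_q\lambda_q(V)$.

(b) The logarithmic derivative of $\Phi_\xi$ in the direction $W$ is at
most $v\|W\|_\infty$ in absolute value. The quantities $\rho$ and $Z_p$
are integrals of products of such weights against a positive measure.
By \eqref{geom},
\begin{equation*}
\|D\log\hat\zeta_q(\gamma)\|\,\le\,\|D\log\zeta_q(\gamma)\|
\,\le\,2v\,(|\gamma|+|\Int\gamma|)\,\le\,4v\,|\gamma|^2\;.
\end{equation*}
Since
\begin{equation*}
\lambda_q(V)\,=\,V(\mb q)-c_0(\mb q)+v^{-1}\,\mf p(\hat\zeta_q)\;,
\end{equation*}
\eqref{ce2} shows that $\lambda_q$ is $C^1$ and gives the bound on its
derivative, with $4e^{-\mf t/4}\le\epsilon$. The same formula gives
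$J_q\le c_0(\mb q)\le|S|e^{-\beta\Delta}$. Finally, $J_q\ge0$ by (a),
because $\Lambda(0)=0$.

(c) By detailed balance, along a closed path the product of the factors
$w$ is equal to the product of the jump rates. Hence
$\mb P^{q,V}_{U,t}$ is the measure
$Z_q(\mc W)^{-1}\prod_{\xi\in\mc W}\Phi_\xi\,{\rm d}\sigma$. By
\eqref{ext} and \eqref{poly}, the probability that $\gamma$ is an
external contour is at most $\zeta_q(\gamma)$. As $a_q=0$, all contours
of type $q$ are small, and $\zeta_q(\gamma)\le e^{-\mf t|\gamma|/2}$ by
Lemma \ref{l3}. If $\sigma_s(x)\neq q$, the cell which contains $(x,s)$
lies in the support or in the interior of an external contour. This has
probability at most $\sum_{j\ge1}C^je^{-\mf tj/2}\le\epsilon$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
On the finite-dimensional space $\ms V$, $\Lambda$ is the maximum of the
affine functions $V\mapsto\mu(V)-\ms I(\mu)$, indexed by a compact set
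and upper semicontinuous in $\mu$. The set $\ms M(V)$ is convex and
compact. By Danskin's theorem, the subdifferential of $\Lambda$ at $V$
consists of the restrictions to $\ms V$ of the measures in $\ms M(V)$.
By Theorem \ref{t1}(a), it is also the convex hull of the derivatives
$D\lambda_q(V)$ with $q$ stable. These are affinely independent by
Theorem \ref{t1}(b).

For $s\in\bb R^Q$, let $V^s=\sum_qs_q\mb 1\{\sigma(0)=q\}$, and let
$\bar J=\max_qJ_q$. On the cube $\max_q|s_q|\le2\bar J$ we have
$V^s\in\ms V_0$, because $\kappa<\Delta$. By Theorem \ref{t1}(b), the
map $s\mapsto(s_q-\lambda_q(V^s))_{q\in Q}$ sends $0$ to $(J_q)$ and is
$\epsilon$-Lipschitz in the supremum norm. It therefore has a fixed
point $s^*$ in this cube, and $|s^*_q-J_q|\le2\epsilon\bar J$. At
$V^*=V^{s^*}$ all the functions $\lambda_q$ vanish, so every $q$ is
stable and $\Lambda(V^*)=0$.

Choose $\mu_q\in\ms M(V^*)$ with restriction $D\lambda_q(V^*)$. On the
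convex set $\ms M(V^*)$ we have $\ms I(\mu)=\mu(V^*)$, which is affine.
The two bounds follow from Theorem \ref{t1}(b), applied to an indicator
function and to $V^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Fix a local function $V$. For large $\beta$, $V/\theta_\beta\in\ms V_0$.
By Theorem \ref{t1}, the Legendre transform of
$\theta_\beta\ms I_\beta$ at $V$ is
\begin{equation*}
\theta_\beta\,\Lambda(V/\theta_\beta)\,=\,
\max_{q\in Q}\big\{V(\mb q)-\theta_\beta J_q\big\}
+O(\epsilon\|V\|_\infty)\;.
\end{equation*}
It converges to $\max_q\{V(\mb q)-j_q\}$, which is finite because
$\min_qJ_q=-\Lambda(0)=0$. This limit is the Legendre transform of the
convex, lower semicontinuous functional $\mb I$. It remains to apply
Lemma \ref{l1}.
\end{proof}

\section{The Ising model}
\label{sec7}

In this section we prove Theorem \ref{t3}. We identify a configuration
with its set $A$ of plus spins. Neighbours and components refer to the
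nearest-neighbour graph. Adding to $A$ a site with $j$ neighbours in $A$
changes the energy by $4-2j-h$. For finite $A$, we normalise the energy
as $\bb H(A)=\Per(A)-h|A|$, where $\Per(A)$ counts the bonds between $A$
and its complement.

\subsection*{The hypotheses}

Clearly, (H1) holds with $\Delta=4-h$. Condition (H3) holds with
$\Theta=[2-h]_+$ because $h>0$.

We turn to (H2). Let $A\neq\varnothing,\bb Z^2$, and suppose that no
single flip lowers the energy. Then $h\le2$, and no site outside $A$ has
two neighbours in $A$. The components of $A$ are thus rectangles,
possibly infinite. Fix one of them and one of its sides, of length
$k\le\infty$.

If $kh>2$, add $\lfloor2/h\rfloor+1$ consecutive sites along this side.
After $j$ steps the energy has increased by at most $2-jh$. If $kh<2$,
remove the side site by site. Each step costs at most $h$, and the last
one at most $h-2$. In both cases the path rises by at most $2-h$ and
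ends at a lower energy.

In the remaining case the rectangle is a square of side $2/h$. Add a
full row along one side, and then a column of $2/h+1$ sites along an
adjacent side. The corner site is not in $A$, since otherwise a site of
the row would have two neighbours in $A$. This path also rises by at
most $2-h$, and it gains at least $h$. This proves (H2).

\subsection*{The phase transition}

Let $B$ be a large square centred at the origin, independent of $\beta$,
and $\ms B=\{\sigma=-1\text{ on }B\}$. The finite sets below are at
distance at least two from $B^c$. Fix a probability measure $\nu$ on the
torus and let $u=\sqrt{\nu/\pi}$. Consider the pairs $(x,\sigma)$ with
$\tau_x\sigma\in\ms B$. For such a pair, denote by $u_A$ the value of
$u$ at the configuration obtained from $\sigma$ by flipping the spins in
$x+A$. That configuration has Gibbs weight
$\pi(\sigma)e^{-\beta\bb H(A)}$. For a function $\Psi$ of the pair,
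write
\begin{equation*}
[\![\Psi]\!]\,:=\,N^{-2}\sum_{(x,\sigma)}\pi(\sigma)\,\Psi(x,\sigma)\;.
\end{equation*}
Then
\begin{equation}
\label{i1}
[\![u_\varnothing^2]\!]=\bar\nu(\ms B)\;,\qquad
[\![u_A^2]\!]\le e^{\beta\bb H(A)}\;.
\end{equation}
If $A$ and $A'$ are joined by a fixed path of sets with energies at most
$H$, then \eqref{form} and the Schwarz inequality give
\begin{equation}
\label{i2}
[\![(u_A-u_{A'})^2]\!]\,\le\,C\,e^{\beta H}\,N^{-2}I_N(\nu)\;.
\end{equation}

\begin{proof}[Proof of Theorem \ref{t3}, parts (a) and (b)]
Take $A=\varnothing$ and for $A'$ a square of negative energy. By
\eqref{i1} and \eqref{i2},
\begin{equation*}
\mu(\ms B)\,\le\,Ce^{C\beta}\,\ms I_N(\mu)+2e^{\beta\bb H(A')}\;,\quad
\mu\in\ms P\;.
\end{equation*}
By Proposition \ref{p1}, the same holds for $\ms I$. Hence
$\mu(\ms B)\le1/2$ whenever $\ms I(\mu)=0$ and $\beta$ is large. If
$J_-$ were zero, the minus phase would be stable at $V=0$. Corollary
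\ref{c1} would then provide a zero of $\ms I$ with
$\mu(\ms B)\ge1-\epsilon$, a contradiction. Thus $J_->0$. As
$\min\{J_+,J_-\}=0$, we get $J_+=0$.

Let $\psi_\pm(s)=\lambda_\pm(-s\sigma(0))$. By Theorem \ref{t1},
\begin{equation}
\label{i3}
\psi=\max\{\psi_+,\psi_-\}\;,\quad\psi_+(0)=0\;,\quad\psi_-(0)=-J\;,\quad
|\psi_\pm'\pm1|\le\epsilon
\end{equation}
on the interval $|s|<e^{-\beta\kappa}$. The function $\psi_--\psi_+$ is
strictly increasing and $J\le2e^{-\beta\Delta}$. It therefore has a
unique zero $s_c$, and $s_c=(J/2)\{1+O(\epsilon)\}$. Setting
$m_\pm=-\psi_\pm'(s_c)$ proves (a).

The function $\mf i$ is convex and lower semicontinuous, so
$\mf i(m)=\sup_s\{-sm-\psi(s)\}$. For $m\in[m_-,m_+]$ the supremum is
attained at $s_c$. Since $\psi(s_c)=-s_c\{1+O(\epsilon)\}$, this proves
(b).
\end{proof}

\subsection*{The nucleation rate}

Assume that $h<1$ and $2/h\notin\bb N$, so that $L\ge3$ and
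$(L-1)h<2<Lh$. The geometry below is that of \cite{ns,bm}. Let
$E(k,l)=2(k+l)-hkl$ be the energy of a $k\times l$ rectangle. Then
$\Gamma_*=E(L-1,L)+2-h$.

Denote by $\ms G$ the family of the sets $G$ formed by an
$(L-1)\times L$ rectangle $R_G$ and one extra site attached to a side of
length $L$. They have energy $\Gamma_*$. Let $\mf d(G)$ be the number of
sites outside $G$ with two neighbours in $G$. It is $1$ if the extra
site is at an end of the side, and $2$ otherwise. Denote by $G_i$,
$1\le i\le\mf d(G)$, the sets obtained by adding one of these sites.
Summing over $\ms G$ modulo translations,
\begin{equation}
\label{count}
\sum_G\frac{\mf d(G)}{\mf d(G)+1}\,=\,
4\,\Big\{2\cdot\frac12+(L-2)\,\frac23\Big\}\,=\,K\;.
\end{equation}

\begin{lemma}
\label{l4}
$\liminf_{\beta\to\infty}e^{\beta\Gamma_*}J\ge K$.
\end{lemma}

\begin{proof}
Grow a droplet row by row through squares and rectangles whose sides
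differ by one. A row of length $k$ first raises the energy by $2-h$, and
changes it in total by $2-kh$. Among these rectangles, the
$(L-1)\times L$ one is thus the only one of maximal energy. Hence there
is $\delta>0$ such that, by paths with energies at most
$\Gamma_*-\delta$, $R_G$ is joined to $\varnothing$ and each $G_i$ is
joined to a square of energy at most $-\delta$. Let $\bar u_G$ be the
average of the numbers $u_{G_i}$. By \eqref{i1} and \eqref{i2},
\begin{equation}
\label{i4}
[\![(u_\varnothing-u_{R_G})^2+\bar u_G^2]\!]\,\le\,
C\,e^{-\beta\delta}\big\{e^{\beta\Gamma_*}N^{-2}I_N(\nu)+1\big\}\;.
\end{equation}

Choose one set $G$ in each translation class. For each $(x,\sigma,G)$,
consider the edges which correspond to the pairs $\{R_G,G\}$ and
$\{G,G_i\}$. All these edges are distinct. Indeed, in the endpoint with
more plus spins, the component of the flipped site is $x+G$ or $x+G_i$,
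and together with that site it determines $G$, $x$ and $\sigma$. Each of
these edges has weight $\pi(\sigma)e^{-\beta\Gamma_*}$ in \eqref{form}.
Moreover, for $0<\eta<1$,
\begin{equation*}
\begin{aligned}
&(u_{R_G}-u_G)^2+\sum_i(u_G-u_{G_i})^2
\,\ge\,\frac{\mf d(G)}{\mf d(G)+1}\,(u_{R_G}-\bar u_G)^2\\
&\qquad\ge\,\frac{\mf d(G)}{\mf d(G)+1}\,(1-\eta)\,u_\varnothing^2
-\frac2\eta\,\big\{(u_\varnothing-u_{R_G})^2+\bar u_G^2\big\}\;.
\end{aligned}
\end{equation*}
Add these inequalities, use \eqref{i1}, \eqref{count} and \eqref{i4},
and let $N\to\infty$ by means of Proposition \ref{p1}. For all
$\mu\in\ms P$, we obtain
\begin{equation*}
(1-\eta)\,K\,\mu(\ms B)\,\le\,e^{\beta\Gamma_*}\ms I(\mu)
+C\eta^{-1}e^{-\beta\delta}\big\{e^{\beta\Gamma_*}\ms I(\mu)+1\big\}\;.
\end{equation*}
By Corollary \ref{c1}, there is $\mu\in\ms P$ with
$\mu(\ms B)\ge1-\epsilon$ and $\ms I(\mu)\le(1+4\epsilon)J$. It remains
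to let $\beta\to\infty$ and then $\eta\to0$.
\end{proof}

\begin{lemma}
\label{l5}
$\limsup_{\beta\to\infty}e^{\beta\Gamma_*}J\le K$.
\end{lemma}

\begin{proof}
Let $\ms S$ be the family of the finite connected sets whose
circumscribed rectangle has a side at most $L-1$. If $A\in\ms S$ and
this rectangle is $k\times l$, $k\le l$, then $\Per(A)\ge2(k+l)$ and
$|A|\le kl$. Therefore
\begin{equation}
\label{i5}
\bb H(A)\,\ge\,E(k,l)\,\ge\,4-h\;,\qquad
\bb H(A)\,\ge\,\Big(\frac2{L-1}-h\Big)\,|A|\;.
\end{equation}
The first inequality is strict unless $A$ is the full rectangle.

For connected $A$, let $\chi(A)=1$ on $\ms S$,
$\chi(A)=1/(\mf d(A)+1)$ on $\ms G$, and $\chi(A)=0$ otherwise. Extend
$\chi$ to finite sets by taking the product over the components. On the
subsets of a square $U$, consider the test function
$\varphi(A)=\chi(A)e^{-\beta\bb H(A)/2}$.

Fix $y\in U$ and an edge $\{A,A\cup\{y\}\}$. Write $A=A_0\cup A_1$,
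where $A_0$ is the union of the components of $A$ which contain a
neighbour of $y$, and let $A'=A_0\cup\{y\}$. The set $A_1$ contributes
the factor $\varphi(A_1)^2$ to the corresponding term of \eqref{form}.
Summing over $A_1$,
\begin{equation}
\label{i6}
\frac{\ms D_y(\varphi)}{\|\varphi\|^2}\,\le\,\sum_{A_0}
e^{-\beta\max\{\bb H(A_0),\bb H(A')\}}\,[\chi(A_0)-\chi(A')]^2\;.
\end{equation}
The sum runs over the finite sets $A_0\not\ni y$ such that $A'$ is
connected. In the same way, the probability that $y\in A$ under
$\varphi^2/\|\varphi\|^2$ is at most $\sum e^{-\beta\bb H(A)}$, summed
over the sets in $\ms S\cup\ms G$ which contain $y$. There are at most
$C^j$ connected sets of size $j$ containing $y$. By \eqref{i5}, this
probability tends to $0$ as $\beta\to\infty$, uniformly in $U$ and $y$.

We claim that in every non-zero term of \eqref{i6} the maximum is at
least $\Gamma_*$, with equality only if $(A_0,A')$ is of the form
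$(R_G,G)$ or $(G,G_i)$. There are four cases.

(i) Suppose that $A_0\in\ms S$. Then $A'\notin\ms S$. Hence the
rectangle circumscribed to $A_0$ is $(L-1)\times l$ with $l\ge L$, and
$y$ lies outside it, along a long side. Thus
$\bb H(A')=\bb H(A_0)+2-h\ge E(L-1,l)+2-h\ge\Gamma_*$. Equality holds
only if $A_0$ is a full $(L-1)\times L$ rectangle.

(ii) Suppose that $A_0$ has at least two components, all in $\ms S$.
Again $A'\notin\ms S$. If the rectangle circumscribed to some component
has a side at least $L$, this component has energy at least $E(L-1,L)$.
By \eqref{i5}, $\bb H(A_0)\ge E(L-1,L)+4-h>\Gamma_*$. Otherwise, the
area of each component is at most $(L-1)/4$ times its perimeter. As $y$
has at least two neighbours in $A_0$, $\Per(A_0)\ge\Per(A')\ge4L$. Hence
$\bb H(A_0)\ge4L-hL(L-1)>\Gamma_*$.

(iii) Suppose that $\chi(A_0)\neq0$ and that some component belongs to
$\ms G$. Then $\bb H(A_0)\ge\Gamma_*$, with equality only if
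$A_0=G\in\ms G$. In that case $\bb H(A')\le\Gamma_*$ only if $A'$ is one
of the sets $G_i$, and $\chi(G_i)=0$.

(iv) Suppose that $\chi(A_0)=0$. Then $A'\notin\ms S$, so $A'\in\ms G$,
and $y$ is not its extra site. Since $L\ge3$, $y$ has at least two
neighbours in $A_0$, and $\bb H(A_0)>\bb H(A')=\Gamma_*$.

This proves the claim. By \eqref{i5}, the maximum in a non-zero term is
also at least a positive multiple of $|A_0|$. By dominated convergence
and \eqref{count}, $e^{\beta\Gamma_*}$ times the right-hand side of
\eqref{i6} converges to
\begin{equation*}
\sum_G\big\{(1-\chi(G))^2+\mf d(G)\,\chi(G)^2\big\}
\,=\,\sum_G\frac{\mf d(G)}{\mf d(G)+1}\,=\,K\;.
\end{equation*}

Insert $\varphi$ in the Rayleigh quotient of the matrix in \eqref{box},
and let $|U|\to\infty$. For $s\ge0$, this gives
\begin{equation*}
\psi(s)\,\ge\,s\,\{1-o(1)\}-\{K+o(1)\}\,e^{-\beta\Gamma_*}\;.
\end{equation*}
Take $s=Ke^{-\beta\Gamma_*}$, which is smaller than $e^{-\beta\kappa}$
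for large $\beta$ because $\Gamma_*>\Delta$. Then $\psi(s)\ge-o(s)$,
while $\psi_+(s)\le-(1-\epsilon)s$ by \eqref{i3}. Hence
$-o(s)\le\psi_-(s)\le-J+(1+\epsilon)s$, which proves the lemma.
\end{proof}

Part (c) of Theorem \ref{t3} follows from Lemmata \ref{l4} and \ref{l5},
and from Theorem \ref{t2} with $\theta_\beta=e^{\beta\Gamma_*}$.

\begin{thebibliography}{99}

\bibitem{bgl} L. Bertini, D. Gabrielli, C. Landim: Metastable
$\Gamma$-expansion of finite state Markov chains level two large
deviations rate functions. Ann. Appl. Probab. {\bf 34} (2024).

\bibitem{bt} T. Bodineau, C. Toninelli: Activity phase transition for
constrained dynamics. Comm. Math. Phys. {\bf 311} (2012).

\bibitem{bi} C. Borgs, J. Z. Imbrie: A unified approach to phase
diagrams in field theory and statistical mechanics. Comm. Math. Phys.
{\bf 123} (1989).

\bibitem{bku} C. Borgs, R. Koteck\'y, D. Ueltschi: Low temperature phase
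diagrams for quantum perturbations of classical spin systems. Comm.
Math. Phys. {\bf 181} (1996).

\bibitem{bhs} A. Bovier, F. den Hollander, C. Spitoni: Homogeneous
nucleation for Glauber and Kawasaki dynamics in large volumes at low
temperatures. Ann. Probab. {\bf 38} (2010).

\bibitem{bm} A. Bovier, F. Manzo: Metastability in Glauber dynamics in
the low-temperature limit: beyond exponential asymptotics. J. Stat.
Phys. {\bf 107} (2002).

\bibitem{cm} R. Cerf, F. Manzo: Nucleation and growth for the Ising
model in $d$ dimensions at very low temperatures. Ann. Probab. {\bf 41}
(2013).

\bibitem{dp} P. Dai Pra: Space-time large deviations for interacting
particle systems. Comm. Pure Appl. Math. {\bf 46} (1993).

\bibitem{dm} G. Dal Maso: \emph{An introduction to
$\Gamma$-convergence}. Birkh\"auser, 1993.

\bibitem{dff} N. Datta, R. Fern\'andez, J. Fr\"ohlich: Low-temperature
phase diagrams of quantum lattice systems I. J. Stat. Phys. {\bf 84}
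(1996).

\bibitem{da} E. B. Davies: Explicit constants for Gaussian upper bounds
on heat kernels. Amer. J. Math. {\bf 109} (1987).

\bibitem{ds} P. Dehghanpour, R. H. Schonmann: Metropolis dynamics
relaxation via nucleation and growth. Comm. Math. Phys. {\bf 188}
(1997).

\bibitem{dgm} G. Di Ges\`u, M. Mariani: Full metastable asymptotic of
the Fisher information. SIAM J. Math. Anal. {\bf 49} (2017).

\bibitem{dv} M. D. Donsker, S. R. S. Varadhan: Asymptotic evaluation of
certain Markov process expectations for large time I. Comm. Pure Appl.
Math. {\bf 28} (1975).

\bibitem{fv} S. Friedli, Y. Velenik: \emph{Statistical mechanics of
lattice systems}. Cambridge University Press, 2017.

\bibitem{gj} J. Guioth, R. L. Jack: Dynamical phase transitions for the
activity biased Ising model in a magnetic field. arXiv:2002.00905.

\bibitem{is} S. N. Isakov: Nonanalytic features of the first order phase
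transition in the Ising model. Comm. Math. Phys. {\bf 95} (1984).

\bibitem{ja} R. L. Jack: Ergodicity and large deviations in physical
systems with stochastic dynamics. arXiv:1910.09883.

\bibitem{jg} R. L. Jack, J. P. Garrahan: Metastable states and
space-time phase transitions in a spin-glass model. Phys. Rev. E
{\bf 81} (2010).

\bibitem{ks} D. Kim, I. Seo: Gamma expansions of level two large
deviation rate functionals for metastable diffusions. arXiv:2610.22117.

\bibitem{kl} S. Kim, C. Landim: $\Gamma$-expansion of the
measure-current large deviations rate functional of non-reversible
finite-state Markov chains. arXiv preprint (2024).

\bibitem{kp} R. Koteck\'y, D. Preiss: Cluster expansion for abstract
polymer models. Comm. Math. Phys. {\bf 103} (1986).

\bibitem{ku} J. Kurchan: Six out of equilibrium lectures.
arXiv:0901.1271.

\bibitem{la} C. Landim: Metastability from the large deviations point of
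view: a $\Gamma$-expansion of the level two large deviations rate
functional of non-reversible finite-state Markov chains. Stochastic
Process. Appl. {\bf 165} (2023).

\bibitem{lm} C. Landim, C. Maura: Full $\Gamma$-expansion for the
level-two large deviation rate functionals of non-reversible
one-dimensional diffusions with periodic boundary conditions.
arXiv:2606.17859.

\bibitem{lr} O. E. Lanford, D. Ruelle: Observables at infinity and
states with short range correlations in statistical mechanics. Comm.
Math. Phys. {\bf 13} (1969).

\bibitem{mnos} F. Manzo, F. R. Nardi, E. Olivieri, E. Scoppola: On the
essential features of metastability: tunnelling time and critical
configurations. J. Stat. Phys. {\bf 115} (2004).

\bibitem{ns} E. J. Neves, R. H. Schonmann: Critical droplets and
metastability for a Glauber dynamics at very low temperatures. Comm.
Math. Phys. {\bf 137} (1991).

\bibitem{pl} O. Penrose, J. L. Lebowitz: Rigorous treatment of
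metastable states in the van der Waals--Maxwell theory. J. Stat. Phys.
{\bf 3} (1971).

\bibitem{ss} R. H. Schonmann, S. B. Shlosman: Wulff droplets and the
metastable relaxation of kinetic Ising models. Comm. Math. Phys.
{\bf 194} (1998).

\bibitem{ya} D. A. Yarotsky: Ground states in relatively bounded quantum
perturbations of classical lattice systems. Comm. Math. Phys. {\bf 261}
(2006).

\bibitem{za} M. Zahradn\'\i k: An alternate version of Pirogov--Sinai
theory. Comm. Math. Phys. {\bf 93} (1984).

\end{thebibliography}

\end{document}
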